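\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\tS}{\widetilde{S}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
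\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Abelian varieties with small Seshadri constants have few moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Seshadri constant of a polarized abelian variety from below by its number of moduli. In a family of abelian $g$-folds with $d$ moduli and generic endomorphism ring $\ZZ$, the very general member has Seshadri constant at least $d/(Cg)-\log^2g$, where $C$ is an absolute constant. So any fixed bound on the Seshadri constant leaves only $g^{1+o(1)}$ moduli. This follows from a converse to the theorem of Buser and Sarnak: such a family whose periods are as short as those of Jacobians has $O(g\log^2g)$ moduli.
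\end{abstract}

\maketitle

\section{Introduction}

Let $(A,L)$ be a complex polarized abelian variety of dimension $g$. The local positivity of $L$ is the same at all points, and is measured by the \textit{Seshadri constant}
\[
\epsilon(L)\ =\ \inf_{0\in F\subseteq A}\frac{(L\cdot F)}{\mult_0(F)}\ ,
\]
where $F$ runs over the irreducible curves through the origin. Write $A=\CC^g/\Lambda$ and let $h_L$ be the Hermitian form of $L$. The \textit{Buser--Sarnak invariant} $m(A,L)$ is the minimum of $h_L(\lambda,\lambda)$ over the non-zero periods $\lambda\in\Lambda$. Lazarsfeld \cite{L96} proved that
\begin{equation}\label{eq:laz}
\epsilon(L)\ \geq\ \frac{\pi}{4}\cdot m(A,L)\ .
\end{equation}

These invariants have been studied from two ends. At the bottom, Nakamaye \cite{N96} showed that $\epsilon(L)\geq1$, with equality only when an elliptic curve splits off. Debarre \cite{D04} conjectured that for $g\geq4$ the only indecomposable principal polarizations with $\epsilon<2$ are those of hyperelliptic Jacobians. Lozovanu \cite{Loz20} reduced the case of arbitrary polarizations to this one, and Grushevsky and Shatsila \cite{GS26} have now proved the conjecture. At the top, Buser and Sarnak \cite{BS94} showed by averaging over the whole moduli space $\Ag$ that $m\geq\frac1\pi(2\,g!)^{1/g}$ somewhere on $\Ag$. By \eqref{eq:laz} a very general principal polarization has Seshadri constant of order $g$. Bauer \cite{B98} extended this to all types.

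Much less is known in between. Jacobians satisfy $m\leq\frac3\pi\log(4g+3)$ by \cite{BS94}. They also satisfy $\epsilon\leq\sqrt g$, and $\epsilon<r$ when the curve is $r$-gonal, by \cite{L96}. Similar bounds hold for Prym varieties \cite{B98}. Lazarsfeld asked in \cite{L96} to what extent small Seshadri constants characterize Jacobians, and the stratification of $\Ag$ by $\epsilon$ is discussed in \cite[Section 7]{G09}. All the examples just listed depend on at most $3g$ moduli, out of the $g(g+1)/2$ available.

Our main result says that this is no accident. The \textit{number of moduli} of a family is the dimension of its image in the moduli space of polarized abelian varieties.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Consider a family of polarized abelian varieties of dimension $g\geq2$ over an irreducible variety. Suppose that it has $d$ moduli and that one of its members has endomorphism ring $\ZZ$. Then
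\[
m(A,L)\ \geq\ \frac{d}{Cg}-\log^2g\quad\text{for some member,}
\]
and
\[
\epsilon(L)\ \geq\ \frac{d}{Cg}-\log^2g\quad\text{for a very general member.}
\]
\end{theorem}

Indecomposability would not be enough here. The principally polarized abelian varieties containing an elliptic curve of degree two have $\epsilon\leq2$, and they form a locus of codimension only $g-1$.

\begin{corollary}\label{cor:main}
Let $S$ run over the irreducible subvarieties of $\Ag$, $g\geq2$, that contain a point with endomorphism ring $\ZZ$.
\begin{enumerate}
\item For $M\geq2$, the largest dimension of an $S$ on which $\epsilon\leq M$ lies between $2g-1$ and $Cg(M+\log^2g)$.
\item If $m\leq\frac3\pi\log(4g+3)$ on $S$, then $\dim S=O(g\log^2g)$. If $\epsilon\leq\sqrt g$ on $S$, then $\dim S=O(g^{3/2})$.
\item Fix $\delta>0$. If $g$ is large and $\dim S\geq\delta g^2$, then $\frac{\delta}{2C}\,g\leq\epsilon\leq g$ at a very general point of $S$.
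\end{enumerate}
\end{corollary}

Part (1) extends the dimension count implied by Debarre's conjecture to every threshold, up to a factor $O(\log^2g)$. Part (2) says that, up to the same factor, the Jacobian locus is the largest $S$ satisfying the Buser--Sarnak inequality. To our knowledge no subquadratic bound was known in either case. Part (3) extends the lower bound of Buser--Sarnak and Lazarsfeld, up to a constant, from $\Ag$ to every $S$ with a positive proportion of the moduli.

Theorem \ref{thm:main} thus has the right order of magnitude when $d$ is of order $g^2$, and nearly so when $d$ is of order $g$. We do not know whether it is sharp in between, or whether the term $\log^2g$ is needed. Simple abelian varieties with extra endomorphisms are not treated.

An isogeny reduces the theorem to a subvariety $S\subseteq\Ag$, as in \cite{Loz20}. There is no mean value formula on $S$, so we replace averaging by a minimum principle. Suppose that $m\leq M$ on $S$. We construct a function $G$ that measures the Gaussian mass of the short periods, and look at a point where $G$ is smallest. Near this point $G$ only depends on the metric of a sublattice, say of rank $k$. We show that, after imposing $O(k(M+\log^2g))$ holomorphic equations, $G$ decreases in every direction outside a linear space of large codimension. The count rests on the positivity of the fourth cumulant of a lattice Gaussian, which turns it into the computation of a trace. If $\dim S$ is large, then $S$ has to meet this linear space in excess dimension.

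By the Ax--Schanuel theorem \cite{MPT19}, this can only happen on Hodge loci. The minimum might well lie on one, so we minimize $G$ on the complement of thin tubes around the relevant loci. Staying outside a tube costs one more equation, and the radii can be chosen so that these equations are affordable.

Several ideas are borrowed. The doubling argument and the correlation inequalities in Section \ref{sec:review} are due to Regev and Stephens-Davidowitz \cite{RS17}. The sublattice is selected as in the canonical filtration of Stuhler and Grayson \cite{Gr84}, which is also combined with a variational argument in \cite{RS24}. The subharmonicity of Hodge norms is a basic tool in Forni's work \cite{F02}. Ax--Schanuel was used by Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} to show that compact Hodge generic subvarieties of $\Ag$ have dimension less than $g$.

\section{Notations and preliminaries}

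\subsection{Notations}
Set $n=2g$. Fix a lattice $\Lambda$ of rank $n$ with a unimodular symplectic form $E$, and put $H=\Lambda\otimes\RR$ and $\Gamma=\Sp(\Lambda)$. The Siegel space $\HH$ is the set of complex structures $J\in\Sp(H)$ for which $Q_J(x,y)=E(x,Jy)$ is positive definite. Then $\Ag=\Gamma\backslash\HH$, and the Buser--Sarnak invariant $m(J)$ is the minimum of $Q_J$ on $\Lambda\setminus\{0\}$. By Mahler's criterion, $\{m\geq c\}$ is compact in $\Ag$ for each $c>0$. The preimage in $\HH$ of a subset $S\subseteq\Ag$ is denoted by $\tS$.

When $J$ is fixed we write $\langle x,y\rangle=Q_J(x,y)$, and norms, transposes and covolumes refer to this product. A subspace of $H$ is \textit{rational} if it is spanned by elements of $\Lambda$. Inequalities between symmetric operators are inequalities of quadratic forms. We put $x_+=\max(x,0)$, and write $a\lesssim b$ if $a\leq cb$ for an absolute constant $c$. The error terms in Taylor expansions may depend on all the data.

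\subsection{Charts on the Siegel space}\label{sec:charts}
Fix $J\in\HH$. The Lie algebra of $\Sp(H)$ is $\fk_J\oplus\fp_J$, where $\fk_J$ consists of the skew operators commuting with $J$, and $\fp_J$ of the symmetric operators anticommuting with $J$. For $Z\in\fp_J$ of operator norm less than one, put $J_Z=(1-Z)J(1-Z)^{-1}$. Then
\begin{equation}\label{eq:chart}
Q_{J_Z}(x,y)\ =\ \langle x,(1+Z)(1-Z)^{-1}y\rangle\ =\ \langle x,y\rangle+2\langle Zx,y\rangle+2\langle Zx,(1-Z)^{-1}Zy\rangle\ .
\end{equation}
This is the Harish-Chandra chart at $J$. It is holomorphic for the complex structure $Z\mapsto\pm JZ$ on $\fp_J$, the sign being a matter of convention. It extends to an algebraic open embedding of $\fp_J$ in the Lagrangian Grassmannian $\check\HH$.

By an \textit{equation at $J$} we mean a holomorphic polynomial on $\fp_J$ vanishing at $0$. The \textit{Hermitian part} of a real quadratic form $q$ on $\fp_J$ is $\frac12(q(Z)+q(JZ))$. It differs from $q$ by the real part of a holomorphic quadratic form.

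If $U\subseteq H$ has dimension $k$, then $U+JU$ has complex dimension $j\geq k/2$. So
\begin{equation}\label{eq:codimU}
\codim_\CC\{Z\in\fp_J\ |\ Z(U)=0\}\ =\ \frac{j(2g-j+1)}{2}\ \geq\ \frac{kg}{4}\ .
\end{equation}

\subsection{Hodge loci}
A \textit{tensor} is an element $\tau$ of a finite direct sum of tensor powers of $H$. We denote by $\|\tau\|_J$ its norm for $Q_J$, and by $X\cdot\tau$ the action of an element $X$ of the Lie algebra. We say that $\tau$ is \textit{Hodge at $J$} if it is fixed by the circle $\exp(\RR J)$. The set of such $J$ is a closed analytic subset $D_\tau\subseteq\HH$, and $D_\tau=\HH$ only when $\tau$ is $\Sp(H)$-invariant. A point is \textit{Hodge generic} if all rational tensors that are Hodge there are $\Sp(H)$-invariant. If an irreducible subvariety $S\subseteq\Ag$ contains a Hodge generic point, then such points are dense in $\tS$.

We use the following case of the Ax--Schanuel theorem.

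\begin{theorem}[Mok--Pila--Tsimerman]\label{thm:AS}
Let $S\subseteq\Ag$ be a closed irreducible subvariety of dimension $d$, and $V\subseteq\check\HH$ a closed algebraic subset of pure codimension $c$. If $\dim_J(\tS\cap V)>\max(0,d-c)$, then $J$ is not Hodge generic.
\end{theorem}

Indeed, apply \cite[Theorem 1.1]{MPT19} to $V\times S$. It shows that the image of $J$ lies on a proper weakly special subvariety of positive dimension. As $\mathrm{PSp}_{2g}$ is simple, such a subvariety has no Hodge generic point.

\section{Gaussian sums over period lattices}

In this section we study how the Gaussian mass of a sublattice of $\Lambda$ varies with the complex structure. We first collect the facts we need about lattice Gaussians. Then we bound the number of directions in which the mass can increase.

\subsection{Lattice Gaussians}\label{sec:review}
Let $N$ be a lattice in a Euclidean space, not necessarily of full rank, and let $t>0$. Let $X$ be the random element of $N$ that equals $\lambda$ with probability proportional to $e^{-\pi t|\lambda|^2}$. Its covariance is $\Sigma=\EE(XX^T)$. Its fourth cumulant is the symmetric tensor
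\[
\kappa_{abcd}\ =\ \EE(X_aX_bX_cX_d)-\Sigma_{ab}\Sigma_{cd}-\Sigma_{ac}\Sigma_{bd}-\Sigma_{ad}\Sigma_{bc}\ .
\]
For a matrix $Y$ put $\kappa(Y)=\sum Y_{ab}Y_{cd}\kappa_{abcd}$, which only depends on the symmetric part of $Y$. For symmetric $Y$ and for vectors $u,v$ we have
\begin{align}
\Var\langle YX,X\rangle\ &=\ 2\tr(Y\Sigma Y\Sigma)+\kappa(Y)\ ,\label{eq:var}\\
\Cov\big(\langle u,X\rangle^2,\langle v,X\rangle^2\big)\ &=\ 2\langle\Sigma u,v\rangle^2+\kappa(uv^T)\ .\label{eq:cov}
\end{align}
For $Y$ of rank one the next lemma is in \cite{RS17}, and the same doubling argument gives the general case.

\begin{lemma}\label{lem:kappa}
We have $\kappa(Y)\geq0$ for every $Y$. In particular $\Cov(P(X),P'(X))\geq0$ for any two positive semidefinite quadratic forms $P$ and $P'$.
\end{lemma}

\begin{proof}
Let $X'$ be an independent copy of $X$ and put $X_\pm=X\pm X'$. The pair $(X_+,X_-)$ ranges over all pairs in $N$ that are congruent modulo $2N$, with probability proportional to $e^{-\pi t(|X_+|^2+|X_-|^2)/2}$. So, given their common class in $N/2N$, the vectors $X_+$ and $X_-$ are independent and have the same law. The covariance of $\langle YX_+,X_+\rangle$ and $\langle YX_-,X_-\rangle$ is therefore the variance of their common conditional expectation, and is non-negative. For symmetric $Y$ this covariance is
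\[
2\Var\langle YX,X\rangle-4\,\EE\langle YX,X'\rangle^2\ =\ 2\kappa(Y)
\]
by \eqref{eq:var}. The second assertion follows from \eqref{eq:cov}.
\end{proof}

For $J\in\HH$ and a rational subspace $U\subseteq H$, set
\[
\psi_t(U)\ =\ \psi_t(U,J)\ =\ \log\sum_{\lambda\in\Lambda\cap U}e^{-\pi t\,Q_J(\lambda,\lambda)}\ .
\]
Let $\Sigma_t(U)$ be the covariance of the Gaussian on $\Lambda\cap U$, viewed as an operator on $H$. We write $\covol(U)$ for the covolume of $\Lambda\cap U$ in $U$.

\begin{lemma}\label{lem:basic}
Let $U,U'$ be rational subspaces and $t\geq1$.
\begin{enumerate}
\item $\psi_t(U+U')+\psi_t(U\cap U')\geq\psi_t(U)+\psi_t(U')$.
\item $\Sigma_t(U)$ is non-decreasing in $U$ and non-increasing in $t$.
\item $\Sigma_t(U)+J\Sigma_t(U)J^{-1}\leq\frac1{2\pi}$.
\item $\psi_t(U)\geq-\frac12\dim U\cdot\log t-\log\covol(U)$.
\item If $\xi\in H$ and $\langle\xi,\Lambda\cap U\rangle\subseteq\ZZ$, then $\psi_t(U)-\psi_t(U\cap\xi^\perp)\leq\frac12\log\big(1+12\langle\Sigma_t(U)\xi,\xi\rangle\big)$.
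\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P$ and $P'$ be the squared distances to $U$ and $U'$. Put
\[
F(a,b)\ =\ \log\sum_{\lambda\in\Lambda\cap(U+U')}e^{-\pi t|\lambda|^2-aP(\lambda)-bP'(\lambda)}\ .
\]
Lemma \ref{lem:kappa}, applied to other Euclidean structures, gives $\partial_a\partial_bF\geq0$ for $a,b\geq0$. So $F(a,a)+F(0,0)\geq F(a,0)+F(0,a)$, and we let $a\to\infty$.

(2) For the same reason, $\EE\langle u,X\rangle^2$ does not increase when the weights are multiplied by $e^{-aP}$, with $a\geq0$ and $P$ positive semidefinite. Take for $P$ the squared norm, or the squared distance to a subspace with $a\to\infty$.

(3) As $E$ is unimodular, the dual lattice of $\Lambda$ is $J\Lambda$. Differentiating the Poisson summation formula with respect to the metric gives $\Sigma_1(H)+J\Sigma_1(H)J^{-1}=\frac1{2\pi}$. Now use (2).

(4) This follows from the Poisson formula for $\Lambda\cap U$, by keeping only the term at the origin.

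(5) Put $v=\EE\langle\xi,X\rangle^2$, and let $p$ be the probability that $\langle\xi,X\rangle=0$. We need $p^{-2}\leq1+12v$. If $v\leq\frac14$ this follows from $p\geq1-v$. Suppose $v>\frac14$. The function $x\mapsto\EE\cos(2\pi x\langle\xi,X\rangle)$ has integral $p$ over $[-\frac12,\frac12]$. It is non-negative by the Poisson formula, and at least $1-2\pi^2vx^2$. Integrating over $|x|\leq(2\pi^2v)^{-1/2}$ gives $p^{-2}\leq\frac98\pi^2v\leq12v$.
\end{proof}

\subsection{The second variation of the Gaussian mass}
We average over $t$ in order to integrate by parts. Fix a real number $s$ with $1\leq s\leq n$, and define a continuous function on $[1,\frac32]$ by
\[
\varphi(t)\ =\ \begin{cases}
s+n^{14-12t}-1, & 1\leq t\leq\frac76,\\
s(8-6t), & \frac76\leq t\leq\frac43,\\
0, & \frac43\leq t\leq\frac32.
\end{cases}
\]
Let $w=c_0e^{-\varphi}$ be the associated probability density. Then $2\leq c_0\leq6$ and
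\begin{equation}\label{eq:weight}
w(1)\leq6e^{1-n^2-s},\qquad 0\ \leq\ \frac{w'}{w}\ \leq\ 6s+12\log n\cdot\big(1+(\varphi-s)_+\big)\ \lesssim\ n^3\ .
\end{equation}
All integrals below are over $[1,\frac32]$. Set
\[
\Psi(U,J)\ =\ \int\psi_t(U,J)\,w(t)\,dt\ .
\]
By \eqref{eq:chart}, the differential of $\psi_t(U,\cdot)$ at $J$ is $Z\mapsto-2\pi t\tr(Z\Sigma_t(U))$. So by Lemma \ref{lem:basic}(3) the functions $\Psi(U,\cdot)$ are Lipschitz for the invariant metric of $\HH$, uniformly in $U$.

\begin{proposition}\label{prop:local}
There is an absolute constant $C_1\geq1$ with the following property. Let $\eta\geq e^{-s}$ and $\bar\eta=\min(\eta,1)$. Let $J\in\HH$, and let $0\neq U_1\subsetneq\dots\subsetneq U_p=U$ be rational subspaces, with $\dim U=k$. Assume that
\begin{enumerate}
\item[(a)] $\Psi(U,J)\leq\eta k+\bar\eta/2$;
\item[(b)] $\Psi(U_i,J)-\Psi(U',J)\geq\eta-\bar\eta/2$ for each $i$ and each rational hyperplane $U'\subset U_i$.
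\end{enumerate}
Let $G=\sum_i\chi_i(\Psi(U_i,\cdot))$, where the $\chi_i$ are non-decreasing functions of class $C^3$ and $\chi_p'(\Psi(U,J))>0$. Then there are at most $C_1k(s+\log^2n)$ equations at $J$ such that every small common zero $Z$ satisfies $G(J_Z)\leq G(J)$, with equality only if $Z(U)=0$.
\end{proposition}

\begin{proof}
Put $c_i=\chi_i'(\Psi(U_i,J))$. After rescaling $G$ we may assume that $\sum c_i=1$. Consider the following operators on $U$, extended by zero to $H$ when needed:
\[
B_i=\int\Sigma_t(U_i)\,w\,dt,\qquad B=\sum_ic_iB_i,\qquad B'=\sum_ic_i\Sigma_1(U_i)\ .
\]

\textit{\underline{Step 1}: $B$ is positive definite on $U$, and for an absolute constant $c$}
\begin{equation}\label{eq:det}
\det(B+e^{-s}B')\ \leq\ (cn^4)^k\det B\ .
\end{equation}

Set $U_0=0$ and $B_0=0$. Let $V_i$ be the orthogonal complement of $U_{i-1}$ in $U_i$, of dimension $k_i$. We write $T[V_i]$ for the corresponding diagonal block of an operator $T$. Put $\gamma_i=c_i+\dots+c_p>0$, so that $B=\sum\gamma_i(B_i-B_{i-1})$. By Lemma \ref{lem:basic}(2) the $i$-th term is positive semidefinite. It is supported on $U_i$, and its block on $V_i$ is $\gamma_iB_i[V_i]$, which is positive definite. Taking Schur complements successively with respect to $V_p,V_{p-1},\dots$ gives
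\begin{equation}\label{eq:schur}
\det B\ \geq\ \prod_i\gamma_i^{k_i}\det B_i[V_i]\ .
\end{equation}
Let $N_i$ be the projection of $\Lambda\cap U_i$ to $V_i$, and let $\xi$ be a non-zero vector of the dual lattice $N_i^*\subset V_i$. Assumption (b), Lemma \ref{lem:basic}(5) and Jensen's inequality give
\[
\langle B_i\xi,\xi\rangle\ \geq\ \frac{e^{2\eta-\bar\eta}-1}{12}\ \geq\ \frac{\bar\eta e^{2\eta}}{100}\ .
\]
So Minkowski's theorem for $N_i^*$ yields $\det B_i[V_i]\geq\covol(N_i)^2\big(\bar\eta e^{2\eta}/(100n)\big)^{k_i}$. By (a) and Lemma \ref{lem:basic}(4),
\[
\prod_i\covol(N_i)^2\ =\ \covol(U)^2\ \geq\ (2/3)^ke^{-2\eta k-1}\ \geq\ (e^{-2\eta}/5)^k\ .
\]
With \eqref{eq:schur} we get $\det B\geq\big(\bar\eta/(500n)\big)^k\prod\gamma_i^{k_i}$.

For the upper bound we first check that $\tr B_p\lesssim n^3\bar\eta k$. If $\eta\geq1$ this follows from Lemma \ref{lem:basic}(3). Suppose $\eta<1$, so that $\Psi(U,J)\leq2\eta k$. Since $-\partial_t\psi_t(U)=\pi\tr\Sigma_t(U)\leq k/2$, we have $\psi_1(U)\leq3k$. Integrating by parts and using \eqref{eq:weight}, we obtain
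\[
\pi\tr B_p\ \leq\ w(1)\psi_1(U)+\int\psi_t(U)\,w'\,dt\ \lesssim\ e^{-s}k+n^3\eta k\ \lesssim\ n^3\bar\eta k\ .
\]
Now $(B+e^{-s}B')[V_i]\leq\gamma_i(B_p+e^{-s})[V_i]$ by Lemma \ref{lem:basic}(2),(3). Fischer's inequality and the arithmetic-geometric mean inequality give
\[
\det(B+e^{-s}B')\ \leq\ \Big(\frac{\tr B_p}{k}+e^{-s}\Big)^k\prod_i\gamma_i^{k_i}\ .
\]
As $e^{-s}\leq\bar\eta$, this proves \eqref{eq:det}.

\smallskip
\textit{\underline{Step 2}: the trace of the fourth cumulant.}

Let $\kappa_{i,t}$ be the fourth cumulant of the Gaussian on $\Lambda\cap U_i$. On $\Hom(U,H)$ consider the quadratic forms
\[
b(W)=\tr(WBW^T),\qquad K(W)=\sum_ic_i\int\kappa_{i,t}(W)\,w\,dt\ .
\]
The first is positive definite, and the second is positive semidefinite by Lemma \ref{lem:kappa}. We claim that the trace of $K$ with respect to $b$ satisfies
\begin{equation}\label{eq:trace}
\tr_bK\ \lesssim\ k(s+\log^2n)\ .
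\end{equation}

Choose a basis $\xi_1,\dots,\xi_k$ of $U$ that is orthonormal for $B$ and orthogonal for $B'$. Put
\[
v_j(t)=\sum_ic_i\langle\Sigma_t(U_i)\xi_j,\xi_j\rangle,\qquad\mu_j=e^{-s}v_j(1)\ .
\]
Then $v_jw$ is a probability density and $v_j\leq e^s\mu_j$. By \eqref{eq:det} we have $\prod(1+\mu_j)\leq(cn^4)^k$.

If $(e_a)$ is an orthonormal basis of $H$, the maps $e_a\xi_j^T$ form an orthonormal basis for $b$. By \eqref{eq:cov},
\[
\sum_a\kappa_{i,t}(e_a\xi_j^T)\ \leq\ \Cov\big(|X|^2,\langle\xi_j,X\rangle^2\big)\ =\ -\frac1\pi\,\partial_t\langle\Sigma_t(U_i)\xi_j,\xi_j\rangle\ .
\]
Summing and integrating by parts gives
\[
\pi\tr_bK\ \leq\ \sum_jw(1)v_j(1)+\sum_j\int v_jw'\,dt\ .
\]
The first sum is at most $6e^{1-n^2}(cn^4)^k\lesssim1$. For the second, note that $\varphi>s$ only on an interval of length $\frac16$, where $we^{\varphi-s}\leq6e^{-s}$. So Jensen's inequality gives
\[
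\int(\varphi-s)_+\,v_jw\,dt\ \leq\ \log\int e^{(\varphi-s)_+}v_jw\,dt\ \leq\ \log(1+\mu_j)\ .
\]
By \eqref{eq:weight} the second sum is at most $k(6s+12\log n)+12k\log n\cdot\log(cn^4)$. This proves \eqref{eq:trace}.

\smallskip
\textit{\underline{Step 3}: the equations.}

For $Z\in\fp_J$ write $b(Z)$ and $K(Z)$ for the values at $Z|_U$, and note that $b(JZ)=b(Z)$. The value $G(J_Z)$ is a $C^3$ function of the restriction of $Q_{J_Z}$ to $U$. By \eqref{eq:chart} this restriction is
\[
\langle x,y\rangle+2\langle Zx,y\rangle+2\langle Zx,Zy\rangle+O(|Z|\,b(Z))\ ,
\]
where the second term is $O(b(Z)^{1/2})$ and the third is $O(b(Z))$. Taylor's formula gives
\[
G(J_Z)-G(J)\ =\ \sum_i\Big(c_il_i(Z)+c_iq_i(Z)+\tfrac12\chi_i''\cdot l_i(Z)^2\Big)+O(|Z|\,b(Z))\ .
\]
Here $l_i$ is the differential of $\Psi(U_i,\cdot)$ at $J$ and, with $X$ the Gaussian on $\Lambda\cap U_i$,
\[
q_i(Z)\ =\ \int\Big(-2\pi t\,\EE|ZX|^2+2\pi^2t^2\Var\langle ZX,X\rangle\Big)w\,dt\ .
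\]
Write $\Sigma=\Sigma_t(U_i)$. By \eqref{eq:var}, the Hermitian part of the expression in brackets is
\[
-2\pi t\tr\Big(Z\Sigma Z\big(1-\pi t(\Sigma+J\Sigma J^{-1})\big)\Big)+\pi^2t^2\big(\kappa_{i,t}(Z)+\kappa_{i,t}(JZ)\big)\ .
\]
As $t\leq\frac32$, Lemma \ref{lem:basic}(3) gives $1-\pi t(\Sigma+J\Sigma J^{-1})\geq\frac14$. So the Hermitian part $q^h$ of $\sum c_iq_i$ satisfies
\[
q^h(Z)\ \leq\ -\frac\pi2\,b(Z)+23\big(K(Z)+K(JZ)\big)\ .
\]

At most $50\tr_bK$ eigenvalues of $K$ with respect to $b$ exceed $\frac1{50}$. We require $Z|_U$ and $(JZ)|_U$ to be $b$-orthogonal to the corresponding eigenvectors. This is one complex linear equation for each eigenvector, and it forces $q^h(Z)\leq-\frac12b(Z)$. Next we require $l_i(Z)=l_i(JZ)=0$ for all $i$, which is $p\leq k$ complex linear equations. Finally, $\sum c_iq_i-q^h$ is the real part of a holomorphic quadratic form, and we require this form to vanish. On the common zero set,
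\[
G(J_Z)-G(J)\ \leq\ -\tfrac12b(Z)+O(|Z|\,b(Z))\ .
\]
Together with \eqref{eq:trace}, this finishes the proof.
\end{proof}

\section{Tubes around Hodge loci}

In this section $S\subseteq\Ag$ is a closed irreducible subvariety of dimension $d$, and $\sK\subseteq\tS$ is a closed $\Gamma$-invariant subset with compact image in $S$. We first locate the points of $\sK$ where $\tS$ meets a linear space in excess dimension. Then we remove a neighbourhood of them.

\subsection{Transverse points}
We call $J\in\tS$ \textit{transverse} if every complex linear subspace $\fl\subseteq\fp_J$ satisfies
\[
\dim_0\{Z\in\fl\ |\ J_Z\in\tS\}\ \leq\ \max(0,d-\codim\fl)\ .
\]

\begin{lemma}\label{lem:transverse}
There is a finite union $\sT$ of $\Gamma$-orbits of rational tensors $\tau$, each with $\emptyset\neq D_\tau\neq\HH$, such that every point of $\sK\setminus\bigcup_{\tau\in\sT}D_\tau$ is transverse.
\end{lemma}

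\begin{proof}
All the charts of Section \ref{sec:charts} are conjugate under $\Sp(H)$. So the closures in $\check\HH$ of their linear subspaces have degrees bounded in terms of $g$. Let $\mathscr{C}$ be the Chow variety of pure-dimensional effective cycles on $\check\HH$ satisfying this bound. It is projective. By semicontinuity of the fibre dimension, the pairs $(J,V)\in\tS\times\mathscr{C}$ with
\[
J\in V\quad\text{and}\quad\dim_J(\tS\cap V)>\max(0,d-\codim V)
\]
form a closed analytic set. By Remmert's proper mapping theorem its image $\mathscr{E}\subseteq\tS$ is closed analytic. It is $\Gamma$-invariant and contains all non-transverse points.

By Theorem \ref{thm:AS}, the set $\mathscr{E}$ is covered by the countably many $D_\tau\neq\HH$ with $\tau$ rational. So each irreducible component of $\mathscr{E}$ lies in one of them. Choose a compact set whose $\Gamma$-translates cover $\sK$. Only finitely many components meet it, and we take the orbits of the corresponding tensors.
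\end{proof}

\subsection{The complement of the tubes}
We need two facts from Lie theory. First, a proper totally geodesic submanifold of an irreducible symmetric space has real codimension at least the rank \cite{BO18}. The rank of $\HH$ is $g$. Second, a strictly increasing chain of closed connected subgroups of the compact symplectic group of rank $g$ has at most $3g$ members \cite[Theorem 1]{BLS20}.

\begin{proposition}\label{prop:tubes}
Let $J_1\in\sK$ be Hodge generic. There are a closed $\Gamma$-invariant subset $\sK'\subseteq\sK$, containing $J_1$ and consisting of transverse points, and a function $\ell:\sK'\to\{0,\dots,3g\}$ with the following property. For each $J\in\sK'$ there are $\ell(J)$ equations at $J$ and a complex linear subspace $\fl_J\subseteq\fp_J$ such that:
\begin{enumerate}
\item if $Z$ is a small common zero of the equations and $J_Z\in\sK$, then $J_Z\in\sK'$ and $\ell(J_Z)\leq\ell(J)$, with equality only if $Z\in\fl_J$;
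\item if $\ell(J)>0$, then $\codim\fl_J\geq\frac g2+\ell(J)-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\sT$ from Lemma \ref{lem:transverse}. For $\tau\in\sT$ put $\rho_\tau(J)=\|\tau\|_J^2-\min_\HH\|\tau\|^2$. By Proposition \ref{prop:tensor}(1), its zero set is $D_\tau$. Each orbit in $\sT$ lies in a lattice, and the minimum is constant on an orbit. So only finitely many $\rho_\tau$ take a value $\leq1$ on a given compact set.

Call a non-empty intersection of one or more of the $D_\tau$ a \textit{stratum}. For a stratum $D$, let $\tau(D)$ be the tuple of the finitely many $\tau\in\sT$ with $D\subseteq D_\tau$, and let $\rho_D$ be the sum of their functions $\rho_\tau$. Then $D=D_{\tau(D)}$ is a connected totally geodesic complex submanifold. The function $\rho_D$ vanishes exactly on $D$, and differs from $\|\tau(D)\|^2$ by a constant. Again only finitely many $\rho_D$ take a value $\leq1$ on a given compact set.

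We choose radii $1=r_{-1}>r_0>r_1>\dots>0$ inductively. Since $J_1$ lies on no stratum, we can ask that $r_0<\rho_D(J_1)$ for all $D$. We also ask that, for all $i\geq0$, all $J\in\sK$ and all strata $D,D'$,
\begin{equation}\label{eq:radii}
\rho_D(J),\,\rho_{D'}(J)\leq r_i\quad\Longrightarrow\quad D\cap D'\neq\emptyset\ \text{ and }\ \rho_{D\cap D'}(J)<r_{i-1}\ .
\end{equation}
This holds when $r_i$ is small enough. Indeed, by $\Gamma$-invariance we may keep $J$ in a compact set, so that only finitely many pairs $D,D'$ occur. A sequence of counterexamples with $r_i\to0$ would accumulate at a point of some $D\cap D'$, where $\rho_{D\cap D'}$ vanishes.

Define
\[
\sK'\ =\ \{J\in\sK\ |\ \rho_D(J)\geq r_{\dim D}\ \text{ for every stratum }D\}\ .
\]
This set is closed and $\Gamma$-invariant, and it contains $J_1$. Its points are transverse by Lemma \ref{lem:transverse}. Call $D$ \textit{tight} at $J\in\sK'$ if $\rho_D(J)=r_{\dim D}$, and let $\ell(J)$ be the number of tight strata.

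The tight strata form a chain. Otherwise there are two incomparable ones $D,D'$, with $i=\dim D\leq\dim D'$. By \eqref{eq:radii}, $D\cap D'$ is a stratum with $\rho_{D\cap D'}(J)<r_{i-1}$. Its dimension is at most $i-1$, which contradicts $J\in\sK'$.

Write the chain as $D_1\subsetneq\dots\subsetneq D_\ell$. The annihilators of $\tau(D_1),\dots,\tau(D_\ell)$ form a strictly increasing chain of Lie algebras. They are stable under the Cartan involution at a point of $D_1$. So the connected stabilizers of these tensors in the corresponding compact form of $\Sp(H_\CC)$ are also strictly increasing, and $\ell\leq3g$. Moreover, $D_\ell$ has complex codimension at least $g/2$. Hence $\codim D_1\geq\frac g2+\ell-1$.

As equations we take the polynomials that Proposition \ref{prop:tensor}(3) attaches to $\tau(D_1),\dots,\tau(D_\ell)$. We put $\fl_J=\fl_J(\tau(D_1))$, or $\fl_J=\fp_J$ if $\ell=0$. Then (2) follows from Proposition \ref{prop:tensor}(2). At a small common zero $Z$ we have $\rho_{D_i}(J_Z)\geq\rho_{D_i}(J)$ for all $i$, and the inequality for $i=1$ is strict unless $Z\in\fl_J$. The other inequalities defining $\sK'$ stay strict near $J$, by local finiteness. This proves (1).
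\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

We first combine the last two sections to treat Hodge generic subvarieties of $\Ag$. Then we deduce the statements of the introduction.

\subsection{Short periods on Hodge generic subvarieties}

\begin{theorem}\label{thm:generic}
Let $S\subseteq\Ag$ be a closed irreducible subvariety of dimension $d$ containing a Hodge generic point. If $M\geq1$ and $m\leq M$ on $S$, then
\[
d\ \leq\ 200\,C_1\,g\,\big(5M+\log^2(2g)\big)\ .
\]
\end{theorem}

\begin{proof}
Put $s=5M$ and $\beta=C_1(s+\log^2n)$. We assume that $d>200g\beta$ and look for a contradiction. As $d\leq g^2$, we have $\beta<g/200$. In particular $g>200$ and $s\leq n$. We define $\Psi$ using this value of $s$.

\smallskip
\textit{\underline{Step 1}: the leading subspaces.}

Let
\[
\eta\ =\ \inf_{J\in\tS}\ \sup_{U\neq0}\ \frac{\Psi(U,J)}{\dim U}\ ,
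\]
where $U$ runs over the rational subspaces. This is finite, since $\Psi(U,J)\leq\Psi(H,J)$. The line spanned by a shortest period has $\Psi\geq\log(1+2e^{-3\pi M/2})\geq e^{-s}$. So $\eta\geq e^{-s}$. Put $\bar\eta=\min(\eta,1)$ and $\sigma=\bar\eta/(4n^2)$, and define
\[
f_U(J)=\Psi(U,J)-\eta\dim U+\sigma(\dim U)^2,\qquad f=\sup_Uf_U,\qquad f_*=\inf_{\tS}f\ .
\]
The functions $f_U$ are uniformly Lipschitz, so $f$ is continuous. It is $\Gamma$-invariant, and the definition of $\eta$ gives $\sigma\leq f_*\leq\sigma n^2$. Let
\[
\sK\ =\ \{J\in\tS\ |\ f(J)\leq f_*+\sigma/4\}\ .
\]
By Lemma \ref{lem:basic}(4), applied to lines, $m$ has a positive lower bound on $\sK$. So $\sK$ has compact image in $S$.

Call $U$ \textit{leading} at $J\in\sK$ if $f_U(J)>f_*-\sigma/2$. Leading subspaces are non-zero, and they form a chain. Indeed, if $U$ and $U'$ are incomparable, then Lemma \ref{lem:basic}(1) and the strict convexity of the square give
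\[
f_U+f_{U'}\ \leq\ f_{U+U'}+f_{U\cap U'}-2\sigma\ \leq\ 2f_*-\tfrac32\sigma
\]
at $J$, so they are not both leading.

If $U$ is leading and $U'\subset U$ is a rational hyperplane, then
\[
\Psi(U,J)\leq\eta\dim U+2\sigma n^2\quad\text{and}\quad\Psi(U,J)-\Psi(U',J)\geq\eta-2\sigma n\ .
\]
Thus any chain of leading subspaces satisfies conditions (a) and (b) of Proposition \ref{prop:local}.

\smallskip
\textit{\underline{Step 2}: the function to be minimized.}

Put $\delta=\sigma/(20n)$. Choose a Hodge generic point $J_1\in\tS$ with $f(J_1)<f_*+\delta$, and take $\sK'$ and $\ell$ from Proposition \ref{prop:tubes}. For $\theta=(\theta_1,\dots,\theta_n)$ in the open cube $(f_*-2\delta,f_*-\delta)^n$, set
\[
G_\theta\ =\ \sum_{U\neq0}\big(f_U-\theta_{\dim U}\big)_+^4\ .
\]
In a neighbourhood of $J\in\sK$, only the subspaces leading at $J$ contribute, and there are at most $n$ of them. So $G_\theta$ is continuous on $\sK$, jointly with $\theta$. It is $\Gamma$-invariant, and positive on $\sK$ because $f\geq f_*$.

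Let $\nu(\theta)$ be the minimum of $G_\theta$ on $\sK'$. We call the points of $\sK'$ where it is attained \textit{$\theta$-minimizers}. We have $\nu(\theta)\leq G_\theta(J_1)\leq n(3\delta)^4$. So every $\theta$-minimizer $J$ satisfies
\begin{equation}\label{eq:interior}
f(J)\ \leq\ f_*+3n\delta\ <\ f_*+\sigma/4\ .
\end{equation}

\smallskip
\textit{\underline{Step 3}: the choice of $\theta$ and of the minimizer.}

We need a minimizer near which the largest contributing subspace does not change. Let $k(\theta)$ be the least $k\geq0$ such that some $\theta$-minimizer satisfies $f_U\leq\theta_{\dim U}$ for all $U$ of dimension greater than $k$. Since $G_\theta>0$, we have $1\leq k(\theta)\leq n$. By compactness of $\Gamma\backslash\sK'$, the function $k(\theta)$ is lower semicontinuous. Fix a point $\theta$ where it takes its largest value $k$. Then it equals $k$ near $\theta$.

For small $a\geq0$, let $\theta^a$ be obtained from $\theta$ by subtracting $a$ from the coordinates of index greater than $k$. Let $J^a$ be a $\theta^a$-minimizer as in the definition of $k(\theta^a)=k$. Evaluating $G_{\theta^{a+h}}$ at $J^a$ gives
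\[
0\ \leq\ \nu(\theta^{a+h})-\nu(\theta^a)\ \leq\ nh^4
\]
for all small $a,h\geq0$. Hence $\nu(\theta^a)$ is constant. As $G_\theta(J^a)=G_{\theta^a}(J^a)$, the point $J^a$ is a $\theta$-minimizer. For $a>0$ it satisfies
\begin{equation}\label{eq:slack}
f_U\ <\ \theta_{\dim U}\quad\text{whenever }\dim U>k\ .
\end{equation}
This is an open condition on $\sK$, as locally only finitely many $U$ can violate it. Among the $\theta$-minimizers satisfying \eqref{eq:slack}, choose $J$ with $\ell=\ell(J)$ as small as possible.

By the definition of $k(\theta)$, some subspace $U$ of dimension $k$ has $f_U(J)>\theta_k$. Let $U_1\subsetneq\dots\subsetneq U_p=U$ be the subspaces of dimension at most $k$ that are leading at $J$. Near $J$ we have
\[
G_\theta\ =\ \sum_{i=1}^p\big(f_{U_i}-\theta_{\dim U_i}\big)_+^4\ ,
\]
so Proposition \ref{prop:local} applies to $G_\theta$.

\smallskip
\textit{\underline{Step 4}: the contradiction.}

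Propositions \ref{prop:local} and \ref{prop:tubes} give $e\leq k\beta+\ell$ equations at $J$. Let $Y$ be the germ at $0$ of the set of their common zeros $Z$ with $J_Z\in\tS$. Then $\dim Y\geq d-e$.

Let $Z\in Y$ be small. Then $J_Z\in\sK$ by \eqref{eq:interior}, and so $J_Z\in\sK'$ by Proposition \ref{prop:tubes}. Since $G_\theta(J_Z)\leq G_\theta(J)$, the point $J_Z$ is a $\theta$-minimizer, and therefore $Z(U)=0$. It also satisfies \eqref{eq:slack}. So $\ell(J_Z)=\ell$ by the choice of $J$, and therefore $Z\in\fl_J$. We have shown that
\[
Y\ \subseteq\ \fl\ :=\ \{Z\in\fl_J\ |\ Z(U)=0\}\ .
\]

It remains to count. First, $e\leq2g\beta+3g<d$. If $\ell\leq kg/8$, then
\[
e\ <\ \frac{kg}{200}+\frac{kg}{8}\ <\ \frac{kg}{4}\ \leq\ \codim\fl
\]
by \eqref{eq:codimU}. If $\ell>kg/8$, then $k<24$ because $\ell\leq3g$. In this case
\[
e\ <\ \frac g8+\ell\ <\ \frac g2+\ell-1\ \leq\ \codim\fl
\]
by Proposition \ref{prop:tubes}(2). In both cases $\dim Y>\max(0,d-\codim\fl)$. This is impossible, since $J\in\sK'$ is transverse.
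\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}
The following standard argument passes from endomorphisms to Hodge tensors.

\begin{lemma}\label{lem:end}
Let $S\subseteq\Ag$ be an irreducible subvariety of dimension $d>4g$ containing a point with endomorphism ring $\ZZ$. Then $S$ contains a Hodge generic point.
\end{lemma}

\begin{proof}
A very general point of $S$ has endomorphism ring $\ZZ$. So the complexified Lie algebra $\fh$ of its Hodge group is semisimple and acts irreducibly on $H_\CC$. Write $\fh=\fh_1\oplus\dots\oplus\fh_r$ with the $\fh_i$ simple, and $H_\CC=W_1\otimes\dots\otimes W_r$ accordingly. As $J\in\fh$ has only two eigenvalues, it lies in one factor, say $\fh_1$. The Hodge group is the smallest $\QQ$-group containing $\exp(\RR J)$. So the factors are Galois conjugate, and the $W_i$ have the same dimension.

The Hodge tensors at a very general point stay Hodge along $S$. Hence $d\leq\dim\fh^{-1,1}$, and $\dim\fh_1\geq2d>4n$. If $r\geq2$ then $\dim\fh_1\leq(\dim W_1)^2\leq n$, so $r=1$. By the tables of small representations, a non-trivial irreducible representation of a simple Lie algebra $\fh$ of dimension less than $\frac14\dim\fh$ is, up to automorphisms of $\fh$, the standard representation of a classical algebra. As $H_\CC$ is symplectic, $\fh=\mathfrak{sp}(H_\CC)$.
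\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $d>0$ and that the base is smooth. After a finite \'etale base change, the quotient by a maximal isotropic subgroup of the kernel of the polarization gives isogenies $(A,L)\to(A',\Theta)$ onto a family of principally polarized abelian varieties. Here $\Theta$ pulls back to the class of $L$ (see \cite[Proposition 4.1.2]{BL04}). The new family has $d$ moduli and a member with endomorphism ring $\ZZ$. Every period of $A$ is a period of $A'$, so $m(A,L)\geq m(A',\Theta)$.

Let $S\subseteq\Ag$ be the closure of the image of the new family, and put $M=\sup_Sm$. By Lemma \ref{lem:end}, either $d\leq4g$ or Theorem \ref{thm:generic} applies with the bound $\max(M,1)$. As $g\geq2$, in both cases
\[
d\ \leq\ C_0\,g\,(M+\log^2g)
\]
for an absolute constant $C_0$. The image of the family is dense in $S$ and $m$ is continuous. So some member has $m(A,L)\geq d/(2C_0g)-\log^2g$. By \eqref{eq:laz}, which holds for all polarizations \cite[Theorem 5.3.6]{PAG}, this member has $\epsilon(L)\geq d/(4C_0g)-\log^2g$. The Seshadri constant of a very general member is at least that of any member \cite[Example 5.1.11]{PAG}. So we can take $C=4C_0$.
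\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply Theorem \ref{thm:main} to the universal family over a level cover of $S$. This gives the upper bounds in (1) and (2), and the lower bound in (3). The upper bound in (3) is $\epsilon\leq(g!)^{1/g}$. The lower bound in (1) is given by the hyperelliptic Jacobians. They have $2g-1$ moduli and $\epsilon<2$, and a very general one has endomorphism ring $\ZZ$.
\end{proof}

\section{Appendix: the Hodge norm of a tensor}

Here we prove the properties of $\|\tau\|_J$ used in Section 4. The first two are standard consequences of the convexity argument of Kempf and Ness. The third is a form of plurisubharmonicity with its case of equality, in the spirit of Calabi's diastasis. For $J\in\HH$ put
\[
\fl_J(\tau)\ =\ \{Z\in\fp_J\ |\ Z\cdot\tau=(JZ)\cdot\tau=0\}\ .
\]

\begin{proposition}\label{prop:tensor}
Let $\tau$ be a tensor with $D_\tau\neq\emptyset$.
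\begin{enumerate}
\item $D_\tau$ is the set where $\|\tau\|_J$ attains its minimum. It is a connected totally geodesic complex submanifold of $\HH$.
\item $\dim\fl_J(\tau)\leq\dim D_\tau$ for every $J\in\HH$.
\item For every $J\in\HH$ there is an equation $P$ at $J$ such that, for small $Z$,
\[
\|\tau\|_{J_Z}^2\ \geq\ \|\tau\|_J^2+\mathrm{Re}\,P(Z)\ ,
\]
with equality only if $Z\in\fl_J(\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\fm$ be the annihilator of $\tau$ in the Lie algebra of $\Sp(H)$.

(1) Let $J\in D_\tau$. Every point of $\HH$ is $e^{-X}Je^X$ for a unique $X\in\fp_J$, and the norm of $\tau$ there is $\|e^X\tau\|_J$. As $X$ acts symmetrically on tensors, $x\mapsto\|e^{xX}\tau\|_J^2$ is strictly convex unless $X\in\fm$. Its derivative at $0$ is $2\langle X\cdot\tau,\tau\rangle$. This vanishes, because the isometry $J$ fixes $\tau$ and conjugates $X$ to $-X$. So every point of $D_\tau$ is a minimum, and the minima are the points with $X\in\fm\cap\fp_J$. These are conjugates of $J$ by elements fixing $\tau$, so they lie in $D_\tau$. Finally, $\fm\cap\fp_J$ is a Lie triple system. It is stable under $X\mapsto JX=\frac12[J,X]$, since $J\in\fm$.

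(2) For $J'\in D_\tau$ we have $\fm=(\fm\cap\fk_{J'})\oplus(\fm\cap\fp_{J'})$. The form $\tr(X^2)$ is negative definite on the first summand. The second summand is the tangent space of $D_\tau$. Since $\tr(X^2)$ is positive definite on $\fl_J(\tau)\subseteq\fm$, the claim follows.

(3) Write $\fl=\fl_J(\tau)$ and $\rho(Z)=\|\tau\|_{J_Z}^2$. By \eqref{eq:chart}, $\rho(Z)=\langle e^{2X}\tau,\tau\rangle$, where
\[
e^{2X}=(1+Z)(1-Z)^{-1},\qquad X=Z+\frac{Z^3}{3}+\frac{Z^5}{5}+\cdots\ .
\]
Define $Y\in\fp_J$ by $\tr(YW)=\langle W\cdot\tau,\tau\rangle$ for all $W\in\fp_J$. Then
\[
\rho(Z)\ =\ \rho(0)+2\tr(YZ)+2\|Z\cdot\tau\|^2+O(|Z|^3)\ .
\]
We improve the error term by showing that $\rho$ and its differential are constant along $\fl$.

Let $Z\in\fl$ be small. Then $\fm$ contains $[Z,JZ]=-2JZ^2$. The identities
\[
[JZ^2,Z^{2j+1}]=2JZ^{2j+3},\qquad[JZ^2,JZ^{2j+1}]=-2Z^{2j+3}
\]
show that $\fm$ contains all odd powers of $Z$. So $e^X\tau=\tau$ and $\rho(Z)=\rho(0)$. The derivative of $(1+Z)(1-Z)^{-1}$ in the direction $W$ is $2e^XRWRe^X$, where $R=(1-Z^2)^{-1/2}$. Hence $d\rho_Z(W)=2\tr(YRWR)$.

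For $T\in\fm\cap\fp_J$ and $N\in\fk_J$ we have
\[
\tr([T,Y]N)\ =\ \tr(Y[N,T])\ =\ \langle[N,T]\cdot\tau,\tau\rangle\ =\ 0\ ,
\]
because $T$ is symmetric and annihilates $\tau$. As $[T,Y]\in\fk_J$, it vanishes. Taking $T=Z$ and $T=JZ$ gives $ZY=YZ$ and $ZY=-YZ$. So $ZY=YZ=0$, whence $RYR=Y$ and $d\rho_Z=d\rho_0$.

Now take any small $Z$ and write $Z=Z'+Z''$, with $Z'\in\fl$ and $Z''\perp\fl$. Taylor's formula at $Z'$ gives
\[
\rho(Z)\ =\ \rho(0)+2\tr(YZ)+2\|Z\cdot\tau\|^2+O(|Z|\,|Z''|^2)\ .
\]
The Hermitian part of the quadratic term is $\|Z\cdot\tau\|^2+\|(JZ)\cdot\tau\|^2$. It is bounded below by a positive multiple of $|Z''|^2$, so it dominates the error. The linear term and the rest of the quadratic term form the real part of an equation $P$ at $J$. This proves (3).
\end{proof}

\end{document}
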